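\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=24mm]{geometry}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Lm}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Dfi}[Th]{Definition}
\newtheorem{Rm}[Th]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\g}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dvol}{d\mathrm{vol}}

\title{Regularity of Critical Points of Elliptic Scale-Invariant\\ Curvature Energies in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

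\begin{document}
\maketitle

\begin{abstract}
We prove that weak immersions which are critical for an elliptic scale-invariant curvature energy locally parametrize $C^{1,\alpha}$ submanifolds. The dimension, even or odd, the codimension and the ambient Riemannian manifold are arbitrary. The Lagrangian is only $C^1$ and need not be polynomial or convex. For polynomial Lagrangians that are quadratic in the highest derivative, critical points are smooth, and analytic if the data are. For $\int|H|^n$ we obtain the optimal regularity $C^{2,1/(n-1)}$. The proof combines the Noether currents of translations and rotations with a Bourgain--Brezis inequality.
\end{abstract}

\section{Introduction}

A dilation-invariant curvature energy of $n$-dimensional submanifolds controls the tangent plane in a space $W^{s,p}$ with $sp=n$. This just fails to give continuity, and the Euler--Lagrange system contains terms that are merely integrable. To prove regularity one therefore exploits the symmetries of the energy. For the Willmore energy, Rivi\`ere \cite{Ri} did so through conservation laws, which Bernard \cite{Be} identified as Noether currents. See \cite{MoR} for Willmore surfaces in Riemannian manifolds, and \cite{KLL,BR} for non-quadratic energies of surfaces.

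In dimension four, Bernard, Lan, Martino and Rivi\`ere \cite{BLMR} considered $\int|dH|^2$ plus an arbitrary invariant quartic polynomial in the second fundamental form $\II$. This class contains the Euclidean Graham--Reichert energy \cite{GR}. They proved that critical weak immersions are analytic in harmonic coordinates. Lan \cite{Lan} has extended this to every even dimension $n=2s$, for $\int|\g^{s-1}\II|^2$ plus lower-order complete contractions.

In both works the ambient space is Euclidean, and the Lagrangian is a polynomial that is quadratic in the highest derivative. The proofs derive an elliptic system for potentials of the Noether currents from identities adapted to that principal term. The hypotheses exclude all odd dimensions. For every $n\ge3$ they also exclude the classical energies
\begin{equation}\label{classical}
\int|H|^n\,\dvol_g,\qquad \int|\mathring\II|^n\,\dvol_g,\qquad \int|\II|^n\,\dvol_g .
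\end{equation}
The first is Chen's total mean curvature \cite{Ch}, and the second is conformally invariant. We know of no earlier regularity theorem for their weak critical points when $n\geq 3$. In this article we treat all of these energies together.

Fix integers $m>n>s\ge1$ and set $p=n/s$. Let $\Sigma^n$ be a smooth manifold and $(M^m,\bar g)$ a smooth Riemannian manifold. We use the local version of the weak immersions of \cite{MR,BLMR,Lan}.

\begin{Dfi}
A continuous map $\Phi\colon\Sigma\to M$ belongs to $\mathcal I_{s-1,p}(\Sigma,M)$ if it is locally of class $W^{1,\infty}\cap W^{s+1,p}$ and $g=g_\Phi=\Phi^*\bar g$ is locally bounded below by a smooth metric.
\end{Dfi}

Let $\pi$ denote the tangent plane of $\Phi$, identified with the orthogonal projection onto it. Set
\[
A_j=(\g^\perp)^{j-1}\II,\qquad A=(A_1,\dots,A_s),\qquad [A]=\sum_{j=1}^s|A_j|^{1/j}.
\]
We say that $A_j$ has \emph{weight} $j$. We study the energies
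\begin{equation}\label{defE}
E(\Phi)=\int_\Sigma\big(F(A)+G(\Phi,\pi,A)\big)\,\dvol_g .
\end{equation}
Here $F$ is a $C^1$ function on $\bigoplus_{j=1}^s(\R^n)^{\otimes(j+1)}\otimes\R^{m-n}$, evaluated in orthonormal tangent and normal bases, with the following properties.
\begin{enumerate}
\item[(F1)] \emph{Isotropy}: $F$ is invariant under $O(n)\times O(m-n)$.
\item[(F2)] \emph{Scale invariance}: $F(tA_1,t^2A_2,\dots,t^sA_s)=t^nF(A)$ for all $t>0$.
\item[(F3)] \emph{Ellipticity}: there is $\lambda>0$ such that, for all $\vp\in C_c^\infty(\R^n,\R^{m-n})$,
\[
\int_{\R^n}F(0,\dots,0,\g^{s+1}\vp)\ge\lambda\int_{\R^n}|\g^{s+1}\vp|^p .
\]
\end{enumerate}
The term $G$ is of lower order and may be zero. It is a $C^1$ function of a point $z\in M$, an $n$-plane $\pi\subset T_zM$ and tensors $A_j\in(T_zM)^{\otimes(j+2)}$. We assume that for some $\kappa\in(0,1]$, in smooth orthonormal frames and locally uniformly in $z$,
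\begin{equation}\label{G}
|G|+|\p_zG|+|\p_\pi G|\le C(1+[A])^{n-\kappa},\qquad |\p_{A_j}G|\le C(1+[A])^{n-\kappa-j}.
\end{equation}

By the Calder\'on--Zygmund inequality, (F3) holds for the energies \eqref{classical}, and for $|(\g^\perp)^{s-1}H|^{n/s}$ with any $1\le s<n$. It is unaffected by terms, of any sign and size, that vanish when $A_1=\dots=A_{s-1}=0$.

In a chart of $M$, set $\delta E(w)=\frac d{dt}E(\Phi+tw)|_{t=0}$ for smooth compactly supported $w$, the energy being computed on the support of $w$. We call $\Phi$ \emph{critical} if $\delta E=0$. We say that $\delta E$ \emph{is a measure} if locally $|\delta E(w)|\le C\|w\|_{L^\infty}$. Our main result is the following.

\begin{Th}\label{main}
Assume \textup{(F1)--(F3)} and \eqref{G}. Let $\Phi\in\mathcal I_{s-1,p}(\Sigma,M)$ be critical for $E$, or more generally let $\delta E$ be a measure. Then the tangent plane of $\Phi$ is locally H\"older continuous. Moreover, every point of $\Sigma$ has a bi-Lipschitz chart $\Psi$ such that, in suitable coordinates of $M$,
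\[
\Phi\circ\Psi^{-1}(y)=(y,u(y)),\qquad u\in C^{1,\alpha}\cap W^{s+1,p}\quad\text{for some }\alpha>0 .
\]
\end{Th}

In particular, isolated singularities are removable in the class $C^{1,\alpha}$ (Corollary~\ref{point}). For quadratic principal terms we obtain full regularity.

\begin{Th}\label{analytic}
Let $n=2s$ and let $F$ be a polynomial satisfying \textup{(F1)--(F3)}. Let $G$ be a polynomial in $A$ of weight at most $n-1$, with coefficients smooth in $(z,\pi)$. If $\Phi\in\mathcal I_{s-1,2}(\Sigma,M)$ is critical, then $u$ is smooth. If $(M,\bar g)$ and the coefficients of $G$ are real-analytic, so is $u$. The map $\Phi$ has the same regularity in every bi-Lipschitz $g_\Phi$-harmonic chart.
\end{Th}

The case $M=\R^m$, $G=0$ contains the main theorems of \cite{BLMR} and \cite{Lan}. The general case covers, for instance, the four-dimensional Graham--Reichert energy in any Riemannian manifold, since its ambient curvature terms can be placed in $G$. Smoothness fails in the generality of Theorem~\ref{main}, as the next result shows.

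\begin{Th}\label{chen}
Let $n\ge3$ and let $\Phi\in\mathcal I_{0,n}(\Sigma,\R^m)$ be critical for $\int|H|^n\,\dvol_g$. Then $u\in C^{2,1/(n-1)}_\loc$. This exponent is optimal for all $m>n\ge3$.
\end{Th}

Theorem~\ref{main} does not extend to dimensions $n>sp$ (Remark~\ref{cone}). We do not know whether it survives without (F1), that is, when $F$ depends anisotropically on the tangent plane.

The proof runs as follows. Let $P$ be the differential of $\Phi$, and let $V$ be the derivative of the energy with respect to $P$. Up to lower-order terms, $V$ is the divergence-free Noether current of translations. It contains an $L^1$ term, which is why the currents in \cite{BLMR,Lan} lie only in weak-type spaces. A Bourgain--Brezis inequality shows that $V$ is nevertheless bounded on $W^{s,p}$. Thus $V(Q)$ is controlled by $dQ$, with no bound on $\|Q\|_{L^\infty}$.

We then take $Q=\Omega P$, where $\Omega$ is a field of infinitesimal rotations and $d\Omega$ is close to $[d\pi,\pi]$. By rotation invariance, $V(\Omega P)$ is essentially the local energy. By the symmetry of $\II$, the form $d(\Omega P)$ nearly vanishes. This forces the energy to decay. The use of rotation currents follows \cite{Ri,BLMR}, and the way we test them is modelled on the theory of harmonic maps into homogeneous spaces \cite{He,TW}. Neither harmonic coordinates nor an explicit Euler--Lagrange operator are needed.

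\subsubsection*{Organization of the paper.}
Section~\ref{s2} collects notation and linear estimates. Section~\ref{s3} proves the Bourgain--Brezis inequality that we need, and Section~\ref{s4} describes the structure of the Lagrangian. Theorem~\ref{main} is proved in Section~\ref{s5}, and the remaining results in Section~\ref{s6}.

\section{Preliminaries}\label{s2}

\subsection{Notation}
\begin{enumerate}[(i)]
\item $\g$ and $|\cdot|$ are the flat derivative and norm. An $m\times n$ matrix field $Q$ with columns $Q_k$ is identified with the $\R^m$-valued form $Q_k\,dx^k$.
\item If $B\subset\R^n$ is a ball of radius $r$, then $\|\cdot\|_q$ is the norm of $L^q(B)$, and $tB$ is the concentric ball of radius $tr$.
\item We set $\cX(B)=L^\infty\cap W^{s,p}(B)$ and $\cN(b)=\cN(b;B)=\sum_{j=1}^s\|\g^jb\|_{n/j}$. The quantity $\cN$ is scale-invariant, and finite on $W^{s,p}(B)$.
\item $\tilde p=n/(s-\frac12)$, $\mathcal M$ is the maximal operator, and $I_bf=|\cdot|^{b-n}*f$.
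\end{enumerate}

\subsection{Products and commutators}
For $v\in W_0^{s,p}(B)$, the Sobolev inequalities give
\begin{equation}\label{sob}
\cN(v)\le C\|\g^sv\|_p,\qquad \|v\|_{n/t}\le C(t)\,r^t\|\g^sv\|_p\quad(0<t\le1).
\end{equation}
If moreover $b\in\cX(B)$ and $\xi\in W_0^{s-1,p}(B)$, then
\begin{gather}
\|\g^{s-1}(b\xi)-b\g^{s-1}\xi\|_p\le C\cN(b)\|\g^{s-1}\xi\|_p,\label{prod1}\\
\|\g^{s-1}(bv)\|_p+r^{1/2}\|\g^{s-1}(bv)\|_{\tilde p}\le Cr\big(\|b\|_\infty+\cN(b)\big)\|\g^sv\|_p.\label{prod2}
\end{gather}
Both follow from the Leibniz rule and H\"older's inequality. One uses $\|\g^j\xi\|_{n/(j+1)}\le C\|\g^{s-1}\xi\|_p$ and $\|\g^jv\|_{n/(j+1/2)}\le Cr^{1/2}\|\g^sv\|_p$ for $0\le j\le s-1$.

We use the Bogovski\u\i\ operator $T$ of a ball $B$, constructed in \cite[Sec.~3]{CM}. It is linear, lowers the degree of a form by one, and maps $C_c^\infty(B)$ to itself. For $k\in\mathbb Z$ and $1<q<\infty$, it maps forms in $W^{k,q}(\R^n)$ supported in $\overline B$ boundedly to forms in $W^{k+1,q}(\R^n)$ supported in $\overline B$. For such $1$-forms,
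\begin{equation}\label{homotopy}
\xi=dT\xi+Td\xi .
\end{equation}
By scaling, $\|\g^{k+1}T\xi\|_q\le C\|\g^k\xi\|_q$ for $k\ge0$, with $C$ independent of $r$.

\begin{Lm}\label{comm}
Let $b\in\cX(B)$, $v\in W_0^{s,p}(B)$ and $w=T(b\,dv)\in W_0^{s,p}(B)$. Then
\[
\|\g^{s-1}(dw-b\,dv)\|_p+\|\g^sw-b\g^sv\|_p\le C\cN(b)\|\g^sv\|_p .
\]
\end{Lm}
\begin{proof}
We may assume $r=1$. By \eqref{homotopy}, $dw-b\,dv=-T(db\wedge dv)$. In view of \eqref{prod1}, it suffices to bound $db\wedge dv$ in $W^{s-2,p}(\R^n)$. For $s\ge2$ this is H\"older's inequality. For $s=1$, extend $b$ so that $\|b\|_{BMO(\R^n)}\le C\|\g b\|_n$. The div--curl theorem of \cite{CLMS} then gives, for every test $(n-2)$-form $\phi$,
\[
\Big|\int db\wedge dv\wedge\phi\Big|=\Big|\int b\,dv\wedge d\phi\Big|\le C\|b\|_{BMO}\|\g v\|_n\|\g\phi\|_{L^{n'}(\R^n)}.\qedhere
\]
\end{proof}

\subsection{Elliptic and potential estimates}\label{ell}
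Let $a$ be H\"older continuous and satisfy the Legendre--Hadamard condition. Let $u\in W^{k,2}_\loc$ solve $\int a[\g^ku,\g^k\vp]=\langle\Lambda,\vp\rangle$ for all test functions $\vp$. We use two classical facts, see \cite[Ch.~6]{Mo66} and \cite{DK}.
\begin{itemize}
\item If $\Lambda\in W^{-k,q}_\loc$ with $2\le q<\infty$, then $u\in W^{k,q}_\loc$.
\item If $a\in C^{l,\gamma}$ and $\Lambda$ is a sum of derivatives of order at most $k$ of $C^{l,\gamma}$ functions, then $u\in C_\loc^{k+l,\gamma}$.
\end{itemize}
The next lemma is a form of Adams' inequality \cite{Ad}, proved by Hedberg's method.

\begin{Lm}\label{adams}
For $0<\gamma<1$ there is $\Theta=\Theta(n,\gamma)>1$ with the following property. Let $0\le\rho\in L^\tau(\R^n)$, with $\tau\ge n$, satisfy $\int_{B_t(x)}\rho^n\le Ct^\gamma$ for all balls. Then $I_b(\rho^k)\in L_\loc^{\Theta\tau/(k-b)}$ for all integers $1\le b<k\le n$.
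\end{Lm}
\begin{proof}
Set $k'=k(1-\gamma/n)>b$. H\"older's inequality gives $\int_{B_t(x)}\rho^k\le Ct^{n-k'}$. Hence $I_b(\rho^k)\le C(t^b\mathcal M(\rho^k)+t^{b-k'})$ for all $t>0$, and so $I_b(\rho^k)\le C\mathcal M(\rho^k)^{1-b/k'}$. This function lies in weak $L^q$ for $q=\tau/(k-bk/k')$, and $q>\tau/(k-b)$.
\end{proof}

\section{A Bourgain--Brezis inequality on balls}\label{s3}

\begin{Th}\label{BB}
Let $f\in L^1(B,\R^n)$ satisfy $|\int f\cdot\g w|\le a\|\g^{s+1}w\|_p$ for all $w\in C_c^\infty(B)$. Then
\[
\Big|\int f\cdot Q\Big|\le C(n,s)\big(a+\|f\|_1\big)\|\g^sQ\|_p\qquad\text{for all }Q\in C_c^\infty(\tfrac12B,\R^n).
\]
\end{Th}

This is a local form of inequalities of Bourgain--Brezis \cite{BB} for $s=1$ and of Maz'ya \cite{Ma} for $p=2$. Further exponents are treated in \cite{BRWY} and in the recent works \cite{Ar1,Ar2,DDSWY}. We do not claim the inequality as new, but we give a short direct proof of the form that we use. The principle is that a potential of $f$ can leave $L^{p'}$ only where $f$ resembles a single point mass. It also underlies Stolyarov's work on $\Phi$-inequalities \cite{St}.

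Set $\beta=n-s$ and $q=p'=n/\beta$. For a nonzero finite absolutely continuous measure $\mu\geq0$ of mass $\|\mu\|$, define
\begin{gather*}
k(x,y,z)=\frac{1}{|x-y|^\beta}\,\frac{|y-z|}{|x-y|+|x-z|},\\
I(x)=\int\frac{d\mu(z)}{|x-z|^\beta},\qquad J(x)=\iint\frac{k(x,y,z)}{|x-z|^\beta}\,d\mu(y)\,d\mu(z).
\end{gather*}

\begin{Lm}\label{pole}
We have $\|J/I\|_{L^q(\R^n)}\le C\|\mu\|$.
\end{Lm}
\begin{proof}
Write $\ell(x,y,z)=k(x,y,z)|x-z|^{-\beta}$. The triangle inequality gives $J\le I^2$.

Let $q\ge2$, so that $J/I\le J^{1/2}$. The function $\ell^{q/2}$ is homogeneous of degree $-n$. As a function of $x$, it has singularities of order $n/2$ at $y$ and $z$, and decays like $|x|^{-n-q/2}$. Thus $\int\ell^{q/2}dx$ is a finite constant independent of $y\ne z$. Minkowski's inequality yields $\|J\|_{L^{q/2}}\le C\|\mu\|^2$.

Let $q<2$, so that $(J/I)^q\le JI^{q-2}$. Set $\mathfrak m(y,z)=\mu(B_{|y-z|}(y))$. Every point of this ball is within $2(|x-y|+|x-z|)$ of $x$. Hence
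\[
I(x)\ge2^{-\beta}\,\mathfrak m(y,z)\,(|x-y|+|x-z|)^{-\beta},
\]
and therefore
\[
\int JI^{q-2}dx\le C\iint\mathfrak m(y,z)^{q-2}\Big[\int\ell(x,y,z)\,(|x-y|+|x-z|)^{2\beta-n}dx\Big]d\mu(z)\,d\mu(y).
\]
The integrand in brackets is homogeneous of degree $-n$, has singularities of order $\beta<n$, and decays like $|x|^{-n-1}$. So the bracket is again a finite constant. Since spheres are $\mu$-null,
\[
\int\mathfrak m(y,z)^{q-2}d\mu(z)=\int_0^{\|\mu\|}t^{q-2}dt=\frac{\|\mu\|^{q-1}}{q-1}.
\]
Integrating in $y$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{BB}]
By scaling, $B$ is the unit ball. Assume $f\neq0$, extend $f$ by zero, and let $\mu=|f|\,dx$. Sobolev's representation formula reads $Q(y)=\sum_{|\gamma|=s}c_\gamma\int(x-y)^\gamma|x-y|^{-n}\p^\gamma Q(x)\,dx$. It therefore suffices to bound
\[
U(x)=\int K(x-y)\cdot f(y)\,dy
\]
in $L^q(\frac12B)$, for any smooth $K\colon\R^n\setminus\{0\}\to\R^n$ homogeneous of degree $-\beta$. By the Hahn--Banach theorem there is $Y\in L^q(B)$, with $\|Y\|_q\le a$, such that $\int f\cdot\g w=\int Y\cdot\g^{s+1}w$ for all $w\in C_c^\infty(B)$.

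Let $x\in\frac12B$ with $I(x)<\infty$, let $z\in B\setminus\{x\}$, and set $R=|x-z|$. We claim that
\begin{equation}\label{ptwise}
|U(x)|\le C\Big(\mathcal MY(x)+\|f\|_1+\int k(x,y,z)\,d\mu(y)\Big).
\end{equation}
Note first that $|x-y|^{-\beta}\le9k(x,y,z)$ whenever $|y-z|\ge R/4$. If $R>1/4$, then $K(x-y)$ is bounded on the remaining region $|y-z|<R/4$, and \eqref{ptwise} follows.

If $R\le1/4$, fix $\chi\in C_c^\infty(B_{1/2}(0))$ equal to $1$ on $B_{1/4}(0)$, and set
\[
\psi(y)=K(x-z)\cdot(y-z)\,\chi\big((y-z)/R\big).
\]
Then $\psi\in C_c^\infty(B\cap B_{2R}(x))$ and $|\g^{s+1}\psi|\le CR^{-n}$. Thus $|\int f\cdot\g\psi|\le C\mathcal MY(x)$. For $|y-z|<R/4$ we have $\g\psi(y)=K(x-z)$, so
\[
|K(x-y)-\g\psi(y)|\le CR^{-\beta-1}|y-z|\le Ck(x,y,z).
\]
For $|y-z|\ge R/4$, both $|K(x-y)|$ and $|\g\psi(y)|$ are at most $C|x-y|^{-\beta}\le Ck(x,y,z)$. This proves \eqref{ptwise}.

Now average \eqref{ptwise} in $z$ against the probability measure $I(x)^{-1}|x-z|^{-\beta}d\mu(z)$. We obtain $|U|\le C(\mathcal MY+\|f\|_1+J/I)$ a.e. in $\frac12B$. Lemma~\ref{pole} and the maximal theorem conclude the proof.
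\end{proof}

\section{Structural identities}\label{s4}

We work on a coordinate ball $B_0$ whose closure is mapped by $\Phi$ into a chart of $M$. From now on, constants may depend on $\Phi$, $E$ and these charts, but not on the small balls $B\subset B_0$ considered below. Let $\theta(z)=\bar g(z)^{1/2}$, which defines an orthonormal coframe of $M$. We write $\theta$ for $\theta(\Phi)$ and set
\[
P=\theta\,\g\Phi,\qquad P^+=(P^{\mathsf T}P)^{-1}P^{\mathsf T},\qquad \pi=PP^+,\qquad\pi^\perp=1-\pi,\qquad\sqrt g=\sqrt{\det P^{\mathsf T}P}.
\]
Then $P\in\cX(B_0)$ takes values in a compact set $\cK$ of matrices of rank $n$, and
\[
\rho:=1+\sum_{j=1}^s|\g^jP|^{1/j}\in L^n(B_0).
\]
Since $dP=d\theta\wedge d\Phi$ and $P=\pi P$, we have
\begin{equation}\label{symm}
d\pi\wedge P=\pi^\perp dP,\qquad\text{and $dP$ is a smooth function of }(\Phi,P).
\end{equation}
This expresses the symmetry of $\II$.

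In our frame the Levi-Civita connection of $M$ along $\Phi$ is $\p_i+\Gamma_i$, where $\Gamma_i$ is a smooth function of $(\Phi,P)$. For $X\in\R^m$ let $D_X=(P^+X)^i(\p_i+\Gamma_i)$, acting on tensors over $\R^m$. Extended by projection to $\R^m$, the tensors $A_j$ are given by
\begin{equation}\label{rec}
A_1(X,Y)=\pi^\perp(D_X\pi)\pi Y,\qquad A_{j+1}(X,Y_0,\dots,Y_j)=\pi^\perp(D_XA_j)(\pi Y_0,\dots,\pi Y_j).
\end{equation}
We expand these formulas and replace each $\g\Phi$ by $\theta^{-1}P$. This exhibits $A_j$ as a function of the \emph{independent} variables $(z,P,\g P,\dots,\g^jP)$, with $z=\Phi$.

Give $\g^iP$ the weight $i$. By a \emph{polynomial} we mean a polynomial in the derivatives of $P$ with coefficients smooth in $(z,P)$. A polynomial of weight at most $j$ is bounded by $C\rho^j$, and its derivative with respect to $\g^iP$ by $C\rho^{j-i}$. Let $A_j^0$ be given by \eqref{rec} with $\Gamma=0$. Induction on $j$ shows that
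\begin{equation}\label{dec}
A_j=A_j^0+A_j^1,\qquad A_j^0=\cS_j\g^j\pi+\sum_{i=1}^{j-1}c_{j,i}\g^i\pi .
\end{equation}
Here $A_j^1$ and $c_{j,i}$ are polynomials of weight at most $j-1$ and $j-i$ respectively, and
\[
(\cS_jZ)(X_1,\dots,X_j,Y)=\pi^\perp Z(P^+X_1,\dots,P^+X_j)\,\pi Y .
\]
If $P$ is replaced by $RP$ with a constant $R\in O(m)$, then $A_j^0$ becomes the rotated tensor $R\cdot A_j^0$. We write $\cS=\cS_s$. Since $\pi^\perp[Z,\pi]\pi=\pi^\perp Z\pi$, we have
\begin{equation}\label{Sbr}
\cS[Z,\pi]=\cS Z .
\end{equation}

Let $F(\pi,A)$ be the value of $F$ on the projection of $A$ to the tangent and normal spaces of $\pi$. By (F1) and (F2), this is a $C^1$, $O(m)$-invariant function, and
\[
|F|+|\p_\pi F|\le C[A]^n,\qquad|\p_{A_j}F|\le C[A]^{n-j}.
\]
Set $\cL(z,P,\dots,\g^sP)=(F+G)\sqrt g$. For compactly supported $Q\in\cX(B_0)$, define
\[
V(Q)=\sum_{i=0}^s\int v_i\cdot\g^iQ,\qquad v_i=\frac{\p\cL}{\p(\g^iP)} .
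\]
The chain rule, \eqref{G} and the bound $[A]\le C\rho$ give
\begin{equation}\label{vi}
|v_i|\le C[A]^{n-s}\rho^{s-i}+C\rho^{n-i-\kappa},\qquad|\p_z\cL|\le C\rho^n .
\end{equation}

For a ball $B=B_r(x)\subset B_0$ we set
\[
\ve=\|\rho\|_n,\qquad N=N(x,r)=\cN(\pi;B)+r^\sigma,\qquad\sigma=\frac\kappa{2p}.
\]
Both $\ve$ and $N$ tend to zero with $r$, uniformly in $x$, and we always assume $r,\ve,N\le1$. The term $r^\sigma$ absorbs lower-order errors, because
\begin{equation}\label{rN}
r\le r^\kappa\le r^{\kappa/2}N^p .
\end{equation}
Every smooth function $c$ satisfies $\cN(c(\Phi,P);B)\le C\ve$. From \eqref{dec} and H\"older's inequality we get
\begin{equation}\label{Abd}
\|A_j\|_{n/j}\le CN,\qquad\|[A]\|_n\le CN^{1/s},\qquad\|A_s-\cS\g^s\pi\|_p\le C(\ve N+r).
\end{equation}
Consequently $\|\p_{A_s}F\|_{p'}\le CN^{p-1}$, and any function $\tilde v_i$ obeying the first bound in \eqref{vi} satisfies
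\begin{equation}\label{vnorm}
\|\tilde v_i\|_{n/(n-i)}\le C\ve^{s-i}N^{p-1}+Cr^\kappa\le CN^{p-1}.
\end{equation}

\begin{Lm}\label{rot}
For all $\Omega\in C_c^\infty(B,\mathfrak{so}(m))$,
\[
\Big|V(\Omega P)-\int\p_{A_s}F\cdot\cS\g^s\Omega\,\sqrt g\Big|\le C(\ve N^{p-1}+r^\kappa)\|\g^s\Omega\|_p .
\]
\end{Lm}
\begin{proof}
The Leibniz rule gives $V(\Omega P)=\sum_{i=0}^s\int k_i\cdot\g^i\Omega$, where $|k_i|\le C\sum_{j\ge i}|v_j|\rho^{j-i}$. Thus $k_i$ obeys the first bound in \eqref{vi}. The terms with $0<i<s$ are handled by \eqref{vnorm} and \eqref{sob}.

For a constant $\Omega\in\mathfrak{so}(m)$, the number $k_0\cdot\Omega$ is the derivative of $\cL$ at $t=0$ when $P,\dots,\g^sP$ are multiplied by $e^{t\Omega}$. Denote this derivative by a dot. The factor $\sqrt g$ is unchanged, $\dot\pi=[\Omega,\pi]$, and $\dot A_j=\Omega\cdot A_j+(\dot A_j^1-\Omega\cdot A_j^1)$. The $O(m)$-invariance of $F$ gives
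\[
\dot F=\sum_j\p_{A_j}F\cdot(\dot A_j^1-\Omega\cdot A_j^1),\qquad\text{so that}\qquad|\dot F|\le C\rho^{n-1}|\Omega| .
\]
Also $|\dot G|\le C\rho^{n-\kappa}|\Omega|$. Hence for variable $\Omega$ the term $i=0$ is at most $C\|\Omega\|_{n/\kappa}\le Cr^\kappa\|\g^s\Omega\|_p$.

Finally, $\g^sP$ enters $\cL$ only through the term $\cS\g^s\pi$ of $A_s$. For antisymmetric $Z$, the differential of $P\mapsto\pi$ sends $ZP$ to $[Z,\pi]$. By \eqref{Sbr},
\[
k_s\cdot\g^s\Omega=(\p_{A_s}F+\p_{A_s}G)\cdot\cS\g^s\Omega\,\sqrt g .
\]
Since $\|\p_{A_s}G\|_{p'}\le Cr^\kappa$, the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s5}

\subsection{The Euler--Lagrange equation and the current of translations}
Let $w\in W^{1,\infty}\cap W^{s+1,p}$ have compact support in $B_0$. Differentiating under the integral sign, which \eqref{vi} allows, we find
\begin{equation}\label{EL}
\delta E(w)=V(\theta\g w)+V\big((\p_z\theta\cdot w)\g\Phi\big)+\int\p_z\cL\cdot w .
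\end{equation}
This expression passes to the limit when $w$ is mollified, by dominated convergence in the term $v_0$. So criticality, and the property that $\delta E$ is a measure, extend to such $w$ and do not depend on the charts. We assume from now on that $|\delta E(w)|\le C\|w\|_\infty$ on $B_0$.

\begin{Lm}\label{transl}
For all $Q\in\cX(B)$ with compact support in $\frac12B$,
\[
|V(\theta Q)|\le CN^{p-1}\|\g^{s-1}dQ\|_p+Cr^{1/2}\|\g^{s-1}Q\|_{\tilde p}.
\]
\end{Lm}
\begin{proof}
By \eqref{EL}, \eqref{vi} and the Sobolev inequalities, every $w\in C_c^\infty(B,\R^m)$ satisfies
\begin{equation}\label{div}
|V(\theta\g w)|\le C\big(\|w\|_\infty+\cN(w)\big)\le Cr^{1/2}\|\g^sw\|_{\tilde p}\le Cr\|\g^{s+1}w\|_p .
\end{equation}
Write $V(\theta Q)=\sum_{i=0}^s\int\tilde v_i\cdot\g^iQ$. The coefficients $\tilde v_i$ obey the first bound in \eqref{vi}, hence also \eqref{vnorm}. For smooth compactly supported $Q$, the terms with $i\ge1$ are thus at most $CN^{p-1}\|\g^sQ\|_p$. Together with \eqref{div} and \eqref{rN}, this gives
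\[
\|\tilde v_0\|_1\le CN^{p-1},\qquad\Big|\int\tilde v_0\cdot\g w\Big|\le CN^{p-1}\|\g^{s+1}w\|_p .
\]
We apply Theorem~\ref{BB} to each row of $\tilde v_0$ and obtain
\begin{equation}\label{strong}
|V(\theta Q)|\le CN^{p-1}\|\g^sQ\|_p\qquad\text{for all }Q\in C_c^\infty(\tfrac12B).
\end{equation}
For such $Q$, write $Q=dTQ+TdQ$, where $T$ is the operator of $\frac12B$. Apply \eqref{div} to $w=TQ$ and \eqref{strong} to $TdQ$. This proves the lemma for smooth $Q$, and the general case follows by mollification.
\end{proof}

\subsection{The current of rotations}
\begin{Prop}\label{cons}
For all $\Omega\in W_0^{s,p}(\frac12B,\mathfrak{so}(m))$, bounded or not,
\[
\Big|\int\p_{A_s}F\cdot\cS\g^s\Omega\,\sqrt g\Big|\le CN^{p-1}\Big(\|\g^{s-1}(d\Omega\wedge P)\|_p+(\ve+r^{\kappa/2})\|\g^s\Omega\|_p\Big).
\]
\end{Prop}
\begin{proof}
Both sides are continuous on $W_0^{s,p}$ by \eqref{prod1}, so we may assume that $\Omega$ is smooth with compact support. Set $Q=\theta^{-1}\Omega P$. By \eqref{symm}, both $Q$ and $dQ-\theta^{-1}d\Omega\wedge P$ are linear in $\Omega$, with coefficients that are smooth functions of $(\Phi,P)$. Lemma~\ref{transl}, \eqref{prod1} and \eqref{prod2} therefore give
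\[
|V(\Omega P)|\le CN^{p-1}\|\g^{s-1}(d\Omega\wedge P)\|_p+Cr\|\g^s\Omega\|_p .
\]
We conclude with Lemma~\ref{rot} and \eqref{rN}.
\end{proof}

\subsection{Regularity}
Set $e(x,r)=r^{1-n}\int_{B_r(x)}|\g\pi|$.

\begin{Prop}\label{cpt}
Consider a sequence of balls $B=B_r(x)\subset B_0$ with $r\to0$ and $e(x,r)=o(N)$. Then $\cN(\pi;\frac14B)=o(N)$.
\end{Prop}
\begin{proof}
Let $\bar\pi$ be the mean of $\pi$ on $B$. After rescaling to the unit ball, $(\pi-\bar\pi)/N$ is bounded in $W^{s,p}$ and tends to zero in $L^1$. By Rellich's theorem it tends to zero in $W^{s-1,p}$.

Let $\zeta\in C_c^\infty(\frac12B)$ be the rescaling of a fixed nonnegative cut-off function, such that $\zeta=1$ on $\frac14B$ and $\eta=\zeta^p$ is smooth. For $\chi\in\{\zeta,\eta\}$, set $h_\chi=\chi(\pi-\bar\pi)$. Then $\|\g^sh_\chi\|_p\le CN$ and
\begin{equation}\label{cut}
\|\g^{s-1}(dh_\chi-\chi\,d\pi)\|_p+\|\g^sh_\chi-\chi\g^s\pi\|_p=o(N).
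\end{equation}
By \eqref{symm} and \eqref{prod2}, we have $\|\g^{s-1}(\chi\,d\pi\wedge P)\|_p\le Cr=o(N)$. Hence \eqref{cut}, \eqref{prod1} and \eqref{Abd} imply
\begin{equation}\label{hfacts}
\|\g^{s-1}(dh_\chi\wedge P)\|_p=o(N),\qquad\|\cS\g^sh_\chi-\chi A_s\|_p=o(N).
\end{equation}
Below, $T$ is the operator of $\frac12B$, and $F_0(\pi,A_s)=F(\pi,0,\dots,0,A_s)$. The function $F_0$ is homogeneous of degree $p$ in $A_s$.

\medskip\noindent\textbf{Step 1: the energy is small.}
Set $\Omega=T([dh_\eta,\pi])$. This matrix field is antisymmetric because $h_\eta$ and $\pi$ are symmetric. Lemma~\ref{comm}, applied entrywise, gives
\[
\|\g^{s-1}(d\Omega-[dh_\eta,\pi])\|_p+\|\g^s\Omega-[\g^sh_\eta,\pi]\|_p=o(N).
\]
Since $\pi P=P$, we have $[dh_\eta,\pi]\wedge P=\pi^\perp dh_\eta\wedge P$. Thus \eqref{hfacts}, \eqref{prod1} and \eqref{Sbr} yield
\[
\|\g^{s-1}(d\Omega\wedge P)\|_p=o(N),\qquad\|\cS\g^s\Omega-\eta A_s\|_p=o(N),\qquad\|\g^s\Omega\|_p\le CN .
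\]
Proposition~\ref{cons} now shows that $\int\eta\,\p_{A_s}F\cdot A_s\,\sqrt g=o(N^p)$.

By Euler's identity $nF=\sum_jj\,\p_{A_j}F\cdot A_j$ and the mean value theorem,
\[
|\p_{A_s}F\cdot A_s-pF_0(\pi,A_s)|\le C\sum_{j<s}[A]^{n-j}|A_j| .
\]
By \eqref{Abd}, the right-hand side has $L^1$ norm at most $CN^{p+1/s}$. Therefore
\begin{equation}\label{small}
\int\zeta^pF_0(\pi,A_s)\sqrt g=o(N^p).
\end{equation}

\noindent\textbf{Step 2: coercivity.}
The matrix $P$ need not be uniformly close to a constant on $B$. We therefore localize in the space of values of $P$. For $Z\in(\R^n)^{\otimes(s+1)}\otimes\R^m$, define
\[
\cF(P,Z)=F_0\big(\pi,\pi^\perp Z(P^+\cdot,\dots,P^+\cdot)\big)\sqrt g .
\]
This function is $C^1$ and homogeneous of degree $p$ in $Z$. So for $P,P'\in\cK$,
\begin{equation}\label{lip}
|\cF(P,Z)-\cF(P',Z')|\le C|P-P'||Z|^p+C(|Z|+|Z'|)^{p-1}|Z-Z'| .
\end{equation}
By (F3) and a linear change of variables, there is $c>0$ such that for every constant $P'\in\cK$, with tangent projection $\pi'$,
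\begin{equation}\label{frozen}
\int\cF(P',\g^{s+1}\vp)\ge c\,\|(\pi')^\perp\g^{s+1}\vp\|_p^p\qquad\text{for all }\vp\in W_0^{s+1,p}(B,\R^m).
\end{equation}

Now write $h=h_\zeta$ and take $Z_{i_1\dots i_sk}=(\p_{i_1}\cdots\p_{i_s}h)P_k$. Then $\|Z\|_p\le CN$ and $\cF(P,Z)=F_0(\pi,\cS\g^sh)\sqrt g$. By \eqref{hfacts} and \eqref{small},
\begin{equation}\label{small2}
\int\cF(P,Z)=o(N^p).
\end{equation}
Fix $\delta>0$. Choose finitely many $P^a\in\cK$ and smooth functions $\chi_a\ge0$, supported within distance $\delta$ of $P^a$, such that $\sum_a\chi_a^p=1$ on $\cK$. Set $b_a=\chi_a(P)$. We claim that for each $a$ there is $\vp_a\in W_0^{s+1,p}(\frac12B,\R^m)$ with
\begin{equation}\label{pot}
\|\g^{s+1}\vp_a-b_aZ\|_p=o(N).
\end{equation}
To see this, set $w_k=T(b_a\,dh\,P_k)$ and $w=w_k\,dx^k$. Since $\cN(b_aP_k)\le C(\delta)\ve\to0$, Lemma~\ref{comm} gives
\[
\|\g^sw-b_aZ\|_p+\|\g^{s-1}(dw-b_a\,dh\wedge P)\|_p=o(N).
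\]
By \eqref{hfacts} and \eqref{prod1}, it follows that $\|\g^{s-1}dw\|_p=o(N)$. Then $\vp_a=Tw$ satisfies $d\vp_a=w-Tdw$, which proves \eqref{pot}.

Let $\pi_a$ be the tangent projection of $P^a$. Using the homogeneity of $\cF$, then \eqref{lip}, \eqref{pot} and \eqref{frozen}, we obtain
\begin{align*}
\int\cF(P,Z)=\sum_a\int\cF(P,b_aZ)&\ge\sum_a\int\cF(P^a,b_aZ)-C\delta N^p\\
&\ge c\sum_a\|b_a\pi_a^\perp Z\|_p^p-C\delta N^p-o(N^p)\\
&\ge c\,\|\pi^\perp Z\|_p^p-C\delta N^p-o(N^p).
\end{align*}
The constant $C$ does not depend on $\delta$, because $\sum_ab_a^p=1$. As $\delta$ is arbitrary, \eqref{small2} gives $\|\pi^\perp Z\|_p=o(N)$. Multiplying by $P^+$, we get $\|\pi^\perp(\g^sh)\pi\|_p=o(N)$.

\medskip\noindent\textbf{Step 3: conclusion.}
By transposition, $\|\pi(\g^sh)\pi^\perp\|_p=o(N)$ as well. Differentiating $\pi^2=\pi$ gives
\[
\|\g^s\pi-(\g^s\pi)\pi-\pi\g^s\pi\|_p\le CN^2 .
\]
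So the blocks $\pi(\g^s\pi)\pi$ and $\pi^\perp(\g^s\pi)\pi^\perp$ are $O(N^2)$ in $L^p$. With \eqref{cut}, we conclude that $\|\g^sh\|_p=o(N)$. Finally, $\cN(\pi;\frac14B)\le\cN(h)=o(N)$ by \eqref{sob}.
\end{proof}

\begin{Co}\label{morrey}
There are $\alpha\in(0,1)$, $r_*>0$ and $C$ such that $N(x,r)\le Cr^\alpha$ whenever $B_{r_*}(x)\subset B_0$ and $r\le r_*$.
\end{Co}
\begin{proof}
Arguing by contradiction with Proposition~\ref{cpt}, we find $\delta,r_*>0$ such that for $r\le r_*$,
\begin{equation}\label{impl}
e(x,r)\le\delta N(x,r)\quad\Longrightarrow\quad\cN(\pi;B_{r/4}(x))\le\tfrac14N(x,r).
\end{equation}
Fix $r\le r_*$ and set $r_i=4^{-i}r$. Let $d_l$ be the $L^n$ norm of $\g\pi$ on $B_{r_l}(x)\setminus B_{r_{l+1}}(x)$. H\"older's inequality gives $e(x,r_i)\le C\sum_{l\ge i}4^{-(n-1)(l-i)}d_l$. By Young's inequality,
\[
\sum_{i\ge0}e(x,r_i)^n\le C\sum_{l\geq0} d_l^n\le CN(x,r)^n .
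\]
Choose an integer $L$, independent of $x$ and $r$, with $C/L\le(\delta/2)^n$ and $4^{-L\sigma}\le\frac14$. Then $e(x,r_i)\le\frac\delta2N(x,r)$ for some $i<L$.

We claim that $N(x,r_L)\le\frac12N(x,r)$. This is clear if $N(x,r_i)\le\frac12N(x,r)$. Otherwise \eqref{impl} applies at radius $r_i$, and
\[
N(x,r_L)\le\tfrac14N(x,r_i)+r_L^\sigma\le\tfrac12N(x,r).
\]
Iterating this inequality proves the corollary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Corollary~\ref{morrey} and Morrey's Dirichlet growth theorem, $\pi\in C_\loc^{0,\alpha}$. Fix $x_0$ and choose affine coordinates in the chart of $M$ so that the tangent plane at $x_0$ is $\R^n\times\{0\}$. Write $\Phi=(\Psi,\Phi')$ accordingly. Near $x_0$ we have $\g\Phi'=\Xi\,\g\Psi$, where the slope $\Xi$ is a smooth function of $(\Phi,\pi)$. In particular $|\g\Psi\,\xi|\ge c|\xi|$ a.e., for all $\xi\in\R^n$.

Let $x,x'$ be near $x_0$, let $B'=B_{2|x-x'|}(x)$, and let $\bar D$ be the mean of $\g\Psi$ on $B'$. Set $\omega=\|\g^2\Psi\|_{L^n(B')}$, which is small. The inequalities of Morrey and Poincar\'e give
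\[
|\Psi(x)-\Psi(x')-\bar D(x-x')|\le C\omega|x-x'|,\qquad|\bar D\xi|\ge(c-C\omega)|\xi| .
\]
So $\Psi$ is bi-Lipschitz near $x_0$, and its image is open by invariance of domain. The function $u=\Phi'\circ\Psi^{-1}$ satisfies $\g u=\Xi\circ\Psi^{-1}\in C^{0,\alpha}$.

Derivatives in $y=\Psi(x)$ are given by $(\g\Psi)^{-\mathsf T}\g_x$. Hence for $1\le j\le s$ the weak derivatives of $u$ satisfy
\[
|\g^{j+1}u|\circ\Psi\le C\sum_{i=1}^j|\g^i\pi|\rho^{j-i}+C\rho^{j-1}.
\]
Thus $u\in W^{s+1,p}$, and on small balls
\begin{equation}\label{umorrey}
\cN(\g u;B_r(y))\le Cr^\alpha .
\end{equation}
This completes the proof.
\end{proof}

The next consequence is an analogue, for weak immersions, of the point removability theorem of Kuwert--Sch\"atzle \cite{KS}.

\begin{Co}\label{point}
If $\Phi\in\mathcal I_{s-1,p}(\Sigma,M)$ is critical on $\Sigma\setminus\{x_0\}$, then the conclusion of Theorem~\ref{main} holds at $x_0$ as well.
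\end{Co}
\begin{proof}
Let $w$ be smooth with $w(x_0)=0$, and let $\eta_r$ be a standard cut-off function on $B_r(x_0)$. Then $|\g^i(\eta_rw)|\le Cr^{1-i}$. By \eqref{EL} and \eqref{vi},
\[
|\delta E(w)|=|\delta E(\eta_rw)|\le C\sum_{i=0}^sr^{-i}\int_{B_r(x_0)}\rho^{n-i}\xrightarrow[r\to0]{}0 .
\]
So $\delta E$ is a Dirac mass at $x_0$ with a vector coefficient, and Theorem~\ref{main} applies.
\end{proof}

\section{Higher regularity and sharpness}\label{s6}

Let $\Phi$ be critical. Replacing $u$ by $u+t\vp$ corresponds to the variation $w=(0,\vp\circ\Psi)$, which lies in $W^{1,\infty}\cap W^{s+1,p}$. The formulas \eqref{rec} commute with the change of variables $\Psi$. Hence $u$ is critical for the energy of graphs. From now on we set
\[
\rho=1+\sum_{j=1}^s|\g^{j+1}u|^{1/j},
\]
cut off outside a small ball. By \eqref{umorrey}, $\rho$ satisfies the hypotheses of Lemma~\ref{adams} with $\tau=n$.

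\begin{proof}[Proof of Theorem~\ref{analytic}]
Give $\g^{j+1}u$ the weight $j$. The Lagrangian of the graph is a polynomial of weight at most $n=2s$, with coefficients smooth in $(y,u,\g u)$. Its quadratic part in $\g^{s+1}u$ is $\cF(P,\theta(0,\g^{s+1}u))$. The Euler--Lagrange system thus reads
\begin{equation}\label{sys}
\int a(y,u,\g u)[\g^{s+1}u,\g^{s+1}\vp]=\sum_{j=0}^{s+1}\int f_j\cdot\g^j\vp .
\end{equation}
The coefficient $a$ is H\"older continuous. It satisfies the Legendre--Hadamard condition by \eqref{frozen}, since $\xi\mapsto\pi^\perp\theta(0,\xi)$ is injective on $\R^{m-n}$. The $f_j$ are polynomials. The weight of $f_0$ is at most $n$, and that of $f_j$ is at most $n+1-j$ for $j\ge1$. Moreover $f_{s+1}$ does not involve $\g^{s+1}u$.

Suppose that $\rho\in L^\tau_\loc$ for some $\tau\ge n$, and set $q=\Theta\tau/s$. For $1\le j<s$ we have $|\g^{j+1}u|\le C+CI_{s-j}(\rho^s)$ locally. Lemma~\ref{adams} gives $\g^{j+1}u\in L_\loc^{\Theta\tau/j}$, and hence $f_{s+1}\in L^q_\loc$.

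For $1\le j\le s$ we have $|\g^j\vp|\le CI_{s+1-j}|\g^{s+1}\vp|$, and Lemma~\ref{adams} gives $I_{s+1-j}|f_j|\in L^q_\loc$. The term $f_0$ is treated like $f_1$, using $|\vp|\le CI_s|\g^s\vp|$. So the right-hand side of \eqref{sys} lies in $W_\loc^{-s-1,q}$, and $\g^{s+1}u\in L^q_\loc$ by Section~\ref{ell}. We have shown that $\rho\in L_\loc^{\Theta\tau}$. By iteration, $u\in W_\loc^{s+1,q}$ for all $q<\infty$.

Fix $\gamma\in(0,1)$. Now $a$ and $f_{s+1}$ are $C^{0,\gamma}$, and the other $f_j$ are locally divergences of $C^{0,\gamma}$ fields. Thus $u\in C^{s+1,\gamma}$. If $u\in C^{s+l,\gamma}$ with $l\ge1$, then $a,f_{s+1}\in C^{l,\gamma}$ and the other $f_j$ are $C^{l-1,\gamma}$. This gives $u\in C^{s+l+1,\gamma}$. Hence $u$ is smooth. For analytic data, \eqref{sys} is an analytic elliptic system, and $u$ is analytic by Morrey's theorem \cite{Mo58}.

Finally, the components of a $g_\Phi$-harmonic chart are weakly harmonic for the metric of the graph. They are therefore smooth, respectively analytic, in $y$. The chart is bi-Lipschitz, so its Jacobian does not vanish and its inverse has the same regularity.
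\end{proof}

\begin{proof}[Proof of Theorem~\ref{chen}]
Set $X=g^{ij}\p_i\p_ju$. The Lagrangian of the graph is $b(\g u)[X,X]^{n/2}$, with $b$ smooth and positive definite. Let $W$ be its derivative with respect to $X$. Then $|W|$ is comparable to $|X|^{n-1}$. Conversely, $X$ is a function of $(\g u,W)$ that is locally Lipschitz in $\g u$ and $\frac1{n-1}$-H\"older in $W$. The Euler--Lagrange system is
\begin{equation}\label{W}
\int W\cdot g^{ij}\p_i\p_j\vp=\int f\cdot\g\vp,\qquad|f|\le C\rho^n,
\end{equation}
where $f$ is a locally Lipschitz function of $(\g u,\g^2u)$.

Suppose that $\rho\in L^\tau_\loc$ with $\tau\ge n$, and set $q=\Theta\tau/(n-1)$. By Lemma~\ref{adams}, the right-hand side of \eqref{W} lies in $W_\loc^{-2,q}$. Given a test function $\psi$, solve $g^{ij}\p_i\p_j\vp=\psi$ on a ball with zero boundary values. The $g^{ij}$ are H\"older continuous, so $\|\vp\|_{W^{2,t}}\le C\|\psi\|_{L^t}$ for $1<t<\infty$. Testing \eqref{W} with a cut-off of $\vp$ improves $W\in L_\loc^{q_0}$ to $W\in L^{q_1}_\loc$, whenever $1<q_0<q_1\le q$ and $1/q_1>1/q_0-1/n$. Starting from $q_0=n'$, we reach $W\in L^q_\loc$ in finitely many steps. Then $X\in L_\loc^{\Theta\tau}$, and $\g^2u\in L_\loc^{\Theta\tau}$ by Calder\'on--Zygmund theory. Iterating, we get $u\in W^{2,q}_\loc$ for all $q<\infty$.

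Equation \eqref{W} now takes the form $\p_j(g^{ij}\p_iW)=\operatorname{div}\tilde f$, where $\tilde f$ is the sum of $-f$ and terms of the form $W\g g^{-1}$. The functions $W$, $\g g$ and $\tilde f$ lie in every $L^q_\loc$. Very weak solutions of such equations belong to $W^{1,q}_\loc$, see \cite[Lem.~2.9]{BLMR}. So $W$ and $X$ are H\"older continuous, and by Schauder theory so is $\g^2u$. Then $\tilde f$ is H\"older continuous and $W\in C^1$. It follows that $X\in C_\loc^{0,1/(n-1)}$, and finally $u\in C_\loc^{2,1/(n-1)}$.

For optimality we use a cylinder over an $n$-elastica with an inflection point, cf.\ \cite{MY}. Near $t=0$, solve
\[
nW''+(n-1)|W|^{2/(n-1)}W=0,\qquad W(0)=0,\quad W'(0)=1,
\]
and define $k$ by $|k|^{n-2}k=W$. Let $\gamma$ be the unit-speed plane curve with curvature $k$ and normal $\nu$. The first variation of $\int|k|^n$ at $\gamma$ is
\[
\int\big(nW\nu\cdot w''+(1-2n)|k|^n\gamma'\cdot w'\big)=-\int\big(nW'\nu+(n-1)|k|^n\gamma'\big)\cdot w' .
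\]
The differential equation shows that the last vector in parentheses is constant, so $\gamma$ is critical.

Let $\Phi(t,y')=(\gamma(t),y',0)\in\R^2\times\R^{n-1}\times\R^{m-n-1}$. The coefficients of its first variation depend only on $t$. Hence $\delta E(w)$ equals the variation of the energy per unit cross-section in the direction $\bar w(t)=\int w\,dy'$. The components of $\bar w$ outside $\R^2$ contribute nothing, by reflection symmetry. Thus $\Phi$ is critical. Since $|H|\sim\frac1n|t|^{1/(n-1)}$ as $t\to0$, its image is not $C^{2,\beta}$ for any $\beta>1/(n-1)$.
\end{proof}

\begin{Rm}\label{cone}
Minimal cones, as in \cite{LO}, show that Theorem~\ref{main} fails above the critical dimension. Let $n\ge3$, and let $\phi\colon S^{n-1}\to S^{m-1}$ be the Veronese minimal immersion, where $m=(n-1)(n+2)/2$. The map $\Phi(x)=|x|\phi(x/|x|)$ has bounded, uniformly positive metric. It satisfies $H=0$ and $|\g^{j+1}\Phi|\le C|x|^{-j}$. For any $s\ge1$ and $p>1$ with $sp<n$, it therefore lies in $\mathcal I_{s-1,p}$ and is a critical point, indeed a minimizer, of $\int|(\g^\perp)^{s-1}H|^p$. Its tangent plane is discontinuous at the origin. The same map is critical for $\int|dH|^2$ in every dimension $n\ge5$.
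\end{Rm}

\end{document}
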